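\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Large anti-invariant cohomology in dimension four]
{Almost complex 4-manifolds with large $J$-anti-invariant cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Draghici, Li and Zhang conjectured that a compact almost complex 4-manifold
with $h^-_J\geq 3$ is integrable. We disprove this conjecture and find the sharp
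statement which replaces it. If $h^-_J\geq 6$, then $J$ is integrable or
$(M,J)$ is a semi-flat elliptic fibration, and in both cases $h^-_J$ equals
$b^+-1$ or $b^+$. Non-integrable elliptic fibrations realize every value of
$h^-_J$. The number 6 is optimal: the intersection of a quadric and a quartic
in $\mathbb{CP}^4$ carries non-integrable structures with $h^-_J=5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected almost complex 4-manifold. Li and Zhang
\cite{LZ} defined $H^+_J$ and $H^-_J$ as the subgroups of $H^2(M;\R)$
represented by closed $J$-invariant and $J$-anti-invariant forms. These
subgroups are complementary, and the dimension $h^-_J$ of $H^-_J$ is at most
$b^+$ \cite{DLZ1}. On a complex surface $h^-_J=2p_g$, which is $b^+-1$ or $b^+$
according as $b_1$ is even or odd. The main theorem of Draghici, Li and Zhang
in \cite{DLZ2} concerns structures $\tilde J\not\equiv\pm J$ which share an
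orientation and a compatible metric with an integrable $J$. It states that
$h^-_{\tilde J}\leq 2$, and that generically $h^-_{\tilde J}=0$. They
conjectured that, with no hypothesis on metrics, $h^-_J$ vanishes generically
and $h^-_J\geq3$ forces integrability (Conjectures 2.4 and 2.5 in \cite{DLZ2}).
The first conjecture was proved by Tan, Wang, Zhang and Zhu \cite{TWZZ}. As for
the second, Hind and Tomassini \cite{HT} showed that it fails on $\R^4$, and
found new compact examples with $h^-_J=2$. The preprint \cite{LU} asserts it for
almost K\"ahler structures, but see Remark \ref{explicit}. We know of no earlier
compact non-integrable example with $h^-_J\geq 3$.

\vspace{0.2cm}

In this paper we show that the second conjecture is false, and we determine what
is true in its place. The exceptions have the following form.

\begin{definition}\label{defell}
An \emph{elliptic fibration} of $(M,J)$ is a $J$-holomorphic map $\pi$ onto a
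compact Riemann surface $B$, with finitely many critical values, whose fibres
are connected $J$-holomorphic curves and whose regular fibres are tori. It is
\emph{semi-flat} if near each regular fibre there are coordinates
$(z,s,t)\in\D\times\R^2/\Z^2$ in which $\pi=z$ and the $(1,0)$-forms are
spanned by
\begin{equation}\label{model}
dz,\qquad ds+\tau(z)\,dt,
\end{equation}
with $\tau$ a smooth map from the disc $\D$ to the upper half-plane.
\end{definition}

\noindent The structure \eqref{model} is integrable exactly when $\tau$ is
holomorphic. Our main result is:

\begin{theorem}\label{main}
Let $(M,J)$ be a compact connected almost complex 4-manifold.

(i) If $h^-_J\geq6$, then $J$ is integrable or $(M,J)$ has a semi-flat elliptic
fibration.

(ii) If $(M,J)$ has a semi-flat elliptic fibration with fibre class
$F\in H_2(M;\R)$, then $h^-_J=b^+-1$ when $F\neq0$, and $h^-_J=b^+$ when $F=0$.

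(iii) The number $6$ in (i) is optimal. The surface
$S=\{\sum z_j^2=\sum z_j^4=0\}\subset\mathbb{CP}^4$ carries non-integrable
almost complex structures with $h^-_J=5$ and with no elliptic fibration,
arbitrarily $C^\infty$-close to its complex structure.
\end{theorem}

Parts (i) and (ii) together characterize the non-integrable structures with
$h^-_J\geq6$. They also give bounds which need no metric hypothesis.

\begin{cor}\label{gap}
Every almost complex structure on a compact connected 4-manifold satisfies
\[ h^-_J\in\{0,1,2,3,4,5\}\cup\{b^+-1,\,b^+\}. \]
If $2\chi(M)+3\sigma(M)>0$, then every non-integrable $J$ has $h^-_J\leq5$.
\end{cor}

\noindent The surface $S$ has $b^+=11$ and $2\chi+3\sigma=8$, so the number $5$
cannot be lowered in either statement.

\vspace{0.2cm}

Section 2 collects the equations satisfied by closed anti-invariant forms and
some facts on pseudoholomorphic curves. An essential input is the theorem of
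Bonthrone and Zhang \cite{BZ} on the zero sets of these forms.

\vspace{0.2cm}

In section 3 we construct the fibration. When $h^-_J\geq6$, the image of the
Nijenhuis tensor is tangent to a foliation on an open set. The leaves extend to
compact curves, and we prove that these have canonical degree zero. The first
step imitates the classical study of the fibres of a Gauss map. Pseudoholomorphic
elliptic fibrations were obtained earlier by Chen and Zhang \cite{CZ}, from a
base-point-free pluricanonical map. No such map is available here, since closed
anti-invariant forms do not come from $\bar\partial$-closed sections of the
canonical bundle.

\vspace{0.2cm}

Section 4 proves semi-flatness and computes $h^-_J$, by an $L^2$ argument in the
spirit of Zucker's Hodge theory for local systems on curves \cite{Zu}.

\vspace{0.2cm}

Section 5 contains the examples. Every value of $h^-_J$ is attained by a
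non-integrable almost K\"ahler structure, and arbitrarily large values occur on
manifolds with no complex structure (Proposition \ref{bundles}). The conjecture
also fails on every compact complex surface with $p_g\geq2$ (Proposition
\ref{flex}). We end with the proof of Theorem \ref{main} (iii).

\section{Definitions and preliminary results}

Throughout, $(M,J)$ is smooth, compact and connected. We write $K$ for the bundle
$\Lambda^{2,0}_J$ and for its Chern class, and we identify $H^2$ with $H_2$. Put
\[ V=\{\phi\in\Omega^{2,0}_J \;|\; d\re\phi=0\}. \]
The forms $\re\phi$, $\phi\in V$, are the closed anti-invariant forms. They are
self-dual and harmonic for any compatible metric. Hence $\dim_\R V=h^-_J$, the
cup product is positive definite on $H^-_J$, and a non-zero element of $V$
vanishes to finite order at every point \cite{AKS}. We fix a norm on $V$.

\subsection{Pseudoholomorphic curves}
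An \emph{irreducible curve} is the image of a $J$-holomorphic map
$u:\Sigma\to M$ from a compact connected Riemann surface, which is an embedding
off a finite set. A \emph{curve} is a finite union of irreducible curves. A
\emph{$J$-disc} is an embedded $J$-holomorphic disc. We use the following
standard facts (see \cite{MS}, Chapter 2 and Appendix E, and \cite{T}, Lemma 5.4).
\begin{itemize}
\item Intersections of distinct $J$-holomorphic curves are isolated and positive.
\item An irreducible curve satisfies $C^2+K\cdot C=2g(\Sigma)-2+2\delta$, where
a singular point of multiplicity $m$ contributes at least $m(m-1)/2$ to $\delta$.
\item Every point has a neighbourhood smoothly foliated by $J$-discs, with any
prescribed complex tangent line at that point.
\item (Similarity principle.) If $|\bar\partial w|\leq \mathrm{const}\,|w|$ on a
disc and $w\not\equiv0$, then near each zero $w=c\zeta^d(1+o(1))$, with $c\neq0$.
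\end{itemize}

\begin{theorem}\label{BZ} (\cite{BZ}, Theorem 1.1)
The zero set of a non-zero $\phi\in V$ is a curve $\bigcup C_i$, possibly empty,
and $K=\sum m_i[C_i]$ for some positive integers $m_i$.
\end{theorem}

\noindent The irreducible curves $C_i$ which occur in this way, for some $\phi$,
will be called \emph{canonical curves}. Next we recall Zariski's lemma.

\begin{lemma}\label{zar}
Let $\Gamma=\bigcup\Gamma_i$ be a connected curve. Suppose that
$D=\sum n_i\Gamma_i$, with $n_i\geq0$ not all zero, satisfies
$D\cdot\Gamma_i=0$ for all $i$. Then all $n_i$ are positive, and the matrix
$(\Gamma_i\cdot\Gamma_j)$ is negative semi-definite, with kernel spanned by $(n_i)$.
\end{lemma}

\begin{proof}
A component with $n_i=0$ meeting the support of $D$ would have
$D\cdot\Gamma_i>0$. The rest follows from
$(\sum x_in_i\Gamma_i)^2=-\sum_{i<j}n_in_j(x_i-x_j)^2\,\Gamma_i\cdot\Gamma_j$.
\end{proof}

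\begin{lemma}\label{near}
Let $\Gamma=\bigcup\Gamma_i$ be a connected curve, and let $C_k$ be irreducible
curves which eventually lie in any given neighbourhood of $\Gamma$. For large
$k$ there are integers $n_{k,i}\geq0$, not all zero, such that in any given
neighbourhood of $\Gamma$ the curve $C_k$ is eventually homologous to
$\sum_i n_{k,i}\Gamma_i$.
\end{lemma}

\begin{proof}
The curve $\Gamma$ is a finite complex, so some neighbourhood has a retraction
$r$ onto it. Define $n_{k,i}$ by $r_*[C_k]=\sum n_{k,i}[\Gamma_i]$. Since $r$
moves the points of $C_k$ by distances tending to zero, the statement on homology
holds. For large $k$, $n_{k,i}$ is then the intersection number of $C_k$ with a
small $J$-disc transverse to $\Gamma_i$ at a smooth point of $\Gamma$. So
$n_{k,i}\geq0$.

On a small ball $J$ is tamed by an exact form, so the diameters of the $C_k$ are
bounded below. Being connected, any subsequence of the $C_k$ therefore
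accumulates at a smooth point of $\Gamma$. A neighbourhood of that point is
filled by transverse $J$-discs, and a curve $C_k$ which meets one of them has
some $n_{k,i}>0$.
\end{proof}

\subsection{The equations for closed anti-invariant forms}
Let $\Phi$ be a local frame of $K$, and consider the real volume form
$\upsilon=\Phi\wedge\bar\Phi$. Write
\[ d\Phi=a\wedge\Phi+\iota_Z\upsilon, \]
where $a$ is a $(0,1)$-form and $Z$ is a vector field of type $(1,0)$. Then
$(d\eta)^{0,2}=\eta(Z)\bar\Phi$ for each $(1,0)$-form $\eta$, so $Z$ represents
the Nijenhuis tensor. Where $Z\neq0$, the image of that tensor is the complex
line $\N\subset TM$ spanned by $\re Z$ and $\im Z$.

Taking the $(2,1)$-part of $d(\phi+\bar\phi)$, we see that $\phi=f\Phi$ has closed
real part if and only if
\begin{equation}\label{E1}
\bar\partial f+fa+\bar f\,\iota_{\bar Z}\bar\Phi=0 .
\end{equation}
In that case
\begin{equation}\label{E2}
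d\im\phi=2\im(f\,\iota_Z\upsilon),
\end{equation}
and applying $d$ once more gives
\begin{equation}\label{E3}
\im\,(Zf+f\operatorname{div}_\upsilon Z)=0 .
\end{equation}
If $\phi,\phi_1\in V$, then \eqref{E1} with $\Phi=\phi_1$ shows that
$w=\phi/\phi_1$ satisfies
\begin{equation}\label{E4}
\bar\partial w=(w-\bar w)\,\iota_{\bar Z}\bar\phi_1
\end{equation}
off the zero set of $\phi_1$. Let $V_x\subset V$ be the subspace of forms
vanishing to order at least two at $x$.

\begin{lemma}\label{jets}
Suppose that $Z_x\neq0$, and let $\ell$ be a complex linear form on $T_xM$ with
kernel $\N_x$. Then $V_x$ has codimension at most $5$ in $V$. The leading Taylor
term at $x$ of a non-zero $\phi\in V_x$ is $c\,\ell^d$, with $c\neq0$. In
particular, a $J$-disc through $x$ on which $\phi$ vanishes is tangent to $\N_x$.
\end{lemma}

\begin{proof}
Let $f$ vanish to order $d\geq1$ at $x$, with leading homogeneous term $P$. By
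\eqref{E1}, $P$ is a holomorphic polynomial on $(T_xM,J_x)$. By \eqref{E3},
$\im(Z_xP)=0$. For $d=1$ this confines $P$ to a space of real dimension $3$, so
the codimension of $V_x$ is at most $2+3$. For $d\geq2$, the holomorphic
polynomial $Z_xP$ is real valued and homogeneous of positive degree. So it is
zero, and $P=c\,\ell^d$.
\end{proof}

We say that an irreducible curve $u:\Sigma\to M$ is \emph{tangent to $\N$} if
$Z\wedge\partial u/\partial\zeta=0$ on all of $\Sigma$. The operator
$f\mapsto\bar\partial f+fa$ makes $u^*K$ a holomorphic line bundle.

\begin{lemma}\label{tangent}
(i) If a non-zero $\phi\in V$ vanishes to order at least two along an open piece
of an irreducible curve, then the curve is tangent to $\N$.

(ii) If $u$ is tangent to $\N$, the elements of $V$ restrict to holomorphic
sections of $u^*K$.
\end{lemma}

\begin{proof}
(i) By \eqref{E1} and the similarity principle, $\phi=f\Phi$ vanishes on the whole
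curve. Near a smooth point choose $(1,0)$-fields $T$, tangent to the curve, and
$W$, transverse to it. Along the curve $f=Tf=\bar\partial f=0$, so $df=O(|Wf|)$.
Thus, by \eqref{E1}, along the curve
\[ \bar T(Wf)=W(\bar Tf)+[\bar T,W]f=O(|Wf|). \]
The smooth locus is connected, so the similarity principle gives $df=0$ on all of
it. Now apply Lemma \ref{jets}.

(ii) The last term of \eqref{E1} pulls back to zero.
\end{proof}

\section{Construction of the elliptic fibration}

In this section we prove the following result.

\begin{theorem}\label{fibration}
If $J$ is not integrable and $h^-_J\geq6$, then $(M,J)$ has an elliptic fibration.
\end{theorem}

\noindent Its hypotheses are assumed until the end of the section.

\subsection{A curve of canonical degree zero}

\begin{lemma}\label{leaves}
There is an open set $U\cong\D\times\D'$ on which $Z\neq0$, with the following
properties.

(i) The plaques $P_b=\{b\}\times\D'$ are tangent to $\N$.

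(ii) For each $b$, some non-zero $\phi_b\in V$ vanishes to order two along $P_b$.

(iii) For each $b$, there are $\psi_0,\psi_1,\psi_2\in V$ such that along $P_b$
we have $\psi_0\neq0$, $\psi_1=\tau\psi_0$ and $\psi_2=\tau^2\psi_0$, where the
function $\tau$ is nowhere real.
\end{lemma}

\begin{proof}
By Lemma \ref{jets}, $V_x\neq0$ wherever $Z_x\neq0$. Choose a connected open set
on which $Z\neq0$ and $\dim V_x$ is constant. There $\gamma(x)=V_x$ is a smooth
map to a Grassmannian of $V$. Let $x\mapsto\phi_x\in V_x$ be a smooth local
family, and let $c\,\ell^2$ be the quadratic Taylor term of $\phi_x$ at $x$
(possibly $c=0$). Differentiate the identity which says that the $1$-jet of
$\phi_x$ at $x$ is zero. For $\xi\in T_xM$, this shows that the element
$\partial_\xi\phi_x$ of $V$ vanishes at $x$ and has differential
$-2c\,\ell(\xi)\ell$ there. Therefore either $d\gamma_x=0$ or
$\ker d\gamma_x=\N_x$, and the second case occurs when some element of $V_x$ has
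$c\neq0$.

If $\gamma$ were constant, a non-zero element of $V$ would vanish on an open set.
So $\ker d\gamma=\N$ on a smaller open set. By the constant rank theorem we may
take this set to be $\D\times\D'$, with $\gamma$ depending only on
$b=(b_1,b_2)\in\D$. After shrinking it, we can choose a smooth family
$\phi_b\in\gamma(b)$ whose quadratic term $c\,\ell^2$ is non-zero at every point
of $P_b$. This gives (i) and (ii). Along $P_b$,
\[ \frac{\partial^2\phi_b}{\partial b_i\partial b_j}
   =2c\,\ell(\partial_{b_i})\,\ell(\partial_{b_j})\,\Phi . \]
These three second derivatives lie in $V$. They give (iii), with
$\tau=\ell(\partial_{b_2})/\ell(\partial_{b_1})$.
\end{proof}

By Theorem \ref{BZ}, for each $b$ some component $C_b$ of $\phi_b^{-1}(0)$ contains
an open piece of $P_b$. Let $u_b:\Sigma_b\to M$ parametrize it. By Lemma
\ref{tangent}, $u_b$ is tangent to $\N$, and $V$ restricts to holomorphic sections
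of $u_b^*K$. The curves $C_b$ may be singular and need not form a smooth family.
The next lemma allows us to differentiate the family nevertheless.

\begin{lemma}\label{generic}
For almost every $b\in\D$ there is a smooth $(0,1)$-form $G\not\equiv0$ on
$\Sigma_b$, with values in $u_b^*K^{-1}$, such that the $1$-form $\im(G\phi)$ is
closed for every $\phi\in V$.
\end{lemma}

\begin{proof}
The complex structures on a closed surface are covered, up to isomorphism, by
countably many smooth finite dimensional families. We can therefore divide the
values of $b$ into countably many classes so that, within one class,
$\Sigma_b=(\Sigma,j_b)$ with $\Sigma$ fixed and $j_b$ in a fixed family. Using a
countable dense subset of $\Sigma$, we can also arrange that $u_b$ embeds a
neighbourhood of a fixed point $\zeta_0$ into $P_b$. It is enough to treat one
class. Let $\mathcal S$ be the set of its pairs $(j_b,u_b)$, inside the separable
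Banach manifold of pairs $(j,u)$ with $u$ of class $W^{1,3}$. Let $p(j,u)$ be the
$\D$-coordinate of $u(\zeta_0)$.

The Cauchy--Riemann equation is elliptic. By the usual finite dimensional
reduction, each $y\in\mathcal S$ has a neighbourhood in $\mathcal S$ contained in
a finite dimensional submanifold $Y$ whose evaluation map
$\mathrm{ev}:Y\times\Sigma\to M$ is smooth. Let $e(y)$ be the least dimension of
such a $Y$, and call $Y$ minimal at $y$ if it has this dimension. In that case
\begin{equation}\label{minimal}
\begin{array}{c}
\mbox{a smooth real function on $Y$ vanishing on $\mathcal S$ near $y$}\\
\mbox{has zero differential at $y$,}
\end{array}
\end{equation}
for otherwise its zero set would be a smaller choice of $Y$. A manifold which is
minimal at $y$ is also minimal at all nearby $y'\in\mathcal S$ with $e(y')=e(y)$.
Since $\mathcal S$ is second countable, there are countably many manifolds $Y$ such
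that at each point of $\mathcal S$ one of them is minimal. By Sard's theorem,
almost every $b$ is a regular value of $p$ on all of them.

Fix such a $b$, and let $Y$ be one of these manifolds, minimal at $y=(j_b,u_b)$.
Choose commuting vector fields $\xi_1,\xi_2$ on $Y$ with $dp(\xi_i)$ independent
at $y$. For $\phi\in V$ consider the closed 3-form
$\beta=\mathrm{ev}^*d\im\phi$ on $Y\times\Sigma$. All curves in $\mathcal S$ are
tangent to $\N$. So by \eqref{E2} the functions
$\beta(\xi_i,\partial_1,\partial_2)$ vanish on $(\mathcal S\cap Y)\times\Sigma$,
where $\partial_1,\partial_2$ are coordinate fields on $\Sigma$. By
\eqref{minimal}, their derivatives along $\xi_1,\xi_2$ vanish on
$\{y\}\times\Sigma$. The equation $d\beta(\xi_1,\xi_2,\partial_1,\partial_2)=0$
now says that $\beta(\xi_1,\xi_2,\cdot)$ is a closed 1-form on $\{y\}\times\Sigma$.

Let $\nu_i=d\,\mathrm{ev}(\xi_i)$, a smooth vector field along $u_b$. By \eqref{E2},
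the closed 1-form is $2\im(G\phi)$, where
\[ G\Phi=\upsilon(Z,\nu_1,\nu_2,du_b(\cdot)). \]
This defines $G$ independently of $\Phi$, because $\iota_Z\upsilon=(d\Phi)^{1,2}$
depends tensorially on $\Phi$. The form $G$ has type $(0,1)$ because
$Z\wedge\partial u_b/\partial\zeta=0$. It is non-zero at $\zeta_0$, where
$\nu_1,\nu_2$ span a complement to $\N$.
\end{proof}

\begin{lemma}\label{degree}
For $b$ as in Lemma \ref{generic}, $K\cdot C_b=0$.
\end{lemma}

\begin{proof}
Take $\psi_0,\psi_1,\psi_2$ from Lemma \ref{leaves}. They are holomorphic on
$\Sigma_b$. So $\tau=\psi_1/\psi_0$ is a meromorphic function on $\Sigma_b$, not a
real constant, and $\psi_2=\tau^2\psi_0$ throughout.

Suppose that $\tau$ is not constant. On the connected set $\Sigma'$ where $\tau$
is finite and unramified, use $\tau=x+iy$ as a coordinate and write
$G\psi_0=k\,d\bar\tau$, with $k$ smooth. Since $d\tau\wedge d\bar\tau$ is
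imaginary, Lemma \ref{generic} gives
\[ \re\big(q(\tau)k_\tau+q'(\tau)k\big)=0 \]
for every real polynomial $q$ of degree at most two. At a point
$\tau_0=x_0+iy_0$ with $y_0\neq0$, take in turn $q=(\tau-x_0)^2+y_0^2$, $q=1$ and
$q=\tau-x_0$. The first choice shows that $k$ is real. The other two then give
$k_x=0$ and $yk_y+2k=0$. Hence $y^2k$ is constant on $\Sigma'$. As $\tau$ is onto
the Riemann sphere, $y$ vanishes somewhere on $\Sigma'$. So $k\equiv0$, which
contradicts $G\not\equiv0$.

Thus $\tau$ is a non-real constant. Both $\im(G\psi_0)$ and $\im(\tau G\psi_0)$
are closed, so $G\psi_0$ is a closed $(0,1)$-form. It is therefore
anti-holomorphic, and it is not identically zero. If $\psi_0$ vanished at a point
$\zeta=0$, the coefficient of $G\psi_0$ would be $\zeta$ times a smooth function.
All its $\bar\zeta$-derivatives would vanish at $0$, which is impossible. So
$\psi_0$ trivializes $u_b^*K$.
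\end{proof}

\begin{prop}\label{first}
There is a canonical curve $C$ with $C\cdot C'=0$ for every canonical curve $C'$.
\end{prop}

\begin{proof}
An irreducible curve contains open pieces of at most countably many plaques. So
there are uncountably many distinct curves $C_b$ with $K\cdot C_b=0$, and two of
them are homologous. If $C$ is one of these two, then $C^2\geq0$, and hence
$C\cdot C'\geq0$ for every irreducible curve $C'$. By Theorem \ref{BZ},
$0=K\cdot C=\sum m_i\,C_i\cdot C$ for the components $C_i$ of the zero set of any
non-zero $\phi\in V$. Every term must vanish.
\end{proof}

\subsection{The fibres}
Call a connected union $\Gamma=\bigcup\Gamma_i$ of finitely many canonical curves
a \emph{fibre} if some $D_\Gamma=\sum n_i\Gamma_i$, with all $n_i>0$, satisfies
$D_\Gamma\cdot C'=0$ for every canonical curve $C'$. By positivity of
intersections, a canonical curve which meets a fibre is one of its components. In
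particular distinct fibres are disjoint. Fibres exist by Proposition \ref{first}.
Note also that at every point some non-zero element of $V$ vanishes, because
$\dim V>2$.

\begin{lemma}\label{open}
Let $\Gamma$ be a fibre, and let $x_k\notin\Gamma$ converge to $x\in\Gamma$. After
passing to a subsequence, $x_k$ lies on an irreducible fibre $C_k$. In any given
neighbourhood of $\Gamma$, $C_k$ is eventually homologous to a positive multiple
of $D_\Gamma$. The $C_k$ converge to $\Gamma$ in the Hausdorff metric.
\end{lemma}

\begin{proof}
Choose $\phi_k\in V$ of norm one vanishing at $x_k$, and a component $C_k$ of its
zero set through $x_k$. We may assume that $\phi_k\to\phi$ and that the $C_k$
converge in the Hausdorff metric. Their limit is a connected subset of
$\phi^{-1}(0)$ containing $x$, so it lies in $\Gamma$. Lemma \ref{near} gives
$[C_k]=\sum n_{k,i}[\Gamma_i]$. The canonical curve $C_k$ is not contained in
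$\Gamma$, so it is disjoint from $\Gamma$. By Lemma \ref{zar},
$\sum n_{k,i}\Gamma_i$ is a positive multiple of $D_\Gamma$. Thus $C_k$ is a fibre.
It eventually meets any small $J$-disc transverse to $\Gamma$, so the Hausdorff
limit is all of $\Gamma$.
\end{proof}

\begin{prop}\label{cover}
The fibres cover $M$.
\end{prop}

\begin{proof}
Their union is non-empty, and it is open by Lemma \ref{open}. Let $x$ be in its
closure. By the same lemma, $x=\lim x_k$ with $x_k$ on an irreducible fibre $C_k$.
Choose $\phi_k$ of norm one vanishing on $C_k$. We may assume that
$\phi_k\to\phi$ and that the $C_k$ converge to a subset of the connected
component $\Gamma$ of $\phi^{-1}(0)$ through $x$. By Lemma \ref{near}, for large
$k$ the curve $C_k$ is homologous to $\sum n_i\Gamma_i$, with $n_i\geq0$ not all
zero. This class is orthogonal to all canonical curves, and all $n_i$ are positive
by Lemma \ref{zar}. So $\Gamma$ is a fibre, and the union of the fibres is closed.
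\end{proof}

Let $B$ be the set of fibres with the Hausdorff metric, and let $\pi:M\to B$ be
the projection. By Lemma \ref{open}, $\pi$ is continuous, so $B$ is compact and
connected. The same lemma shows that only finitely many fibres are reducible. An
irreducible fibre $C$ has $C^2=K\cdot C=0$.

\subsection{The complex structure on the base}

\begin{lemma}\label{holonomy}
Let $\Delta'$ and $\Delta$ be $J$-discs, neither contained in a fibre. A continuous
map $h:\Delta'\to\Delta$ with $\pi\circ h=\pi$ is holomorphic.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible fibre, and let $x\in C$ be a smooth point with
$Z_x\neq0$. By Lemma \ref{jets} there is a non-zero element of $V_x$. It vanishes
on a canonical curve through $x$, which must be $C$. So $T_xC=\N_x$, by Lemma
\ref{jets} again. Hence $C$ is tangent to $\N$, and by Lemma \ref{tangent} the
elements of $V$ restrict to holomorphic sections of a line bundle of degree zero.

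Fix a non-zero $\phi_1\in V$. Its zero set meets only finitely many fibres. By what
we have just seen, each ratio $w=\phi/\phi_1$, $\phi\in V$, is constant on all but
finitely many fibres. The exceptional fibres meet $\Delta'$ in a discrete set. Let
$x\in\Delta'$ lie outside this set, and choose $\phi\neq0$ vanishing at $x$. Then
$w\circ h=w$ near $x$. Take coordinates $\zeta'$ and $\zeta$ centred at $x$ and
$h(x)$. By \eqref{E4} and the similarity principle,
$w=c'\zeta'^{\,d'}(1+o(1))$ on $\Delta'$ and $w=c\,\zeta^d(1+o(1))$ on $\Delta$.
Therefore
\[ h(\zeta')^d=(c'/c)\,\zeta'^{\,d'}(1+o(1)). \]
Comparing winding numbers shows that $d$ divides $d'$. The function
$h(\zeta')/\zeta'^{\,d'/d}$ is continuous on a punctured disc and its $d$-th power
has a non-zero limit at $0$, so it has a limit too. Thus $h$ is complex
differentiable at $x$. By Goursat's theorem $h$ is holomorphic off a discrete set,
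and hence everywhere.
\end{proof}

\begin{prop}\label{base}
The space $B$ is a Riemann surface, and $\pi$ is smooth and $J$-holomorphic. All
but finitely many fibres are irreducible and contain a point where $d\pi\neq0$.
\end{prop}

\begin{proof}
Let $\Gamma\in B$, and let $\Delta$ be a closed $J$-disc with coordinate $\zeta$
which meets $\Gamma$ only at $\zeta=0$. For $b$ near $\Gamma$, the set
$S_b=\pi^{-1}(b)\cap\Delta$ is finite and avoids $\partial\Delta$. By Lemma
\ref{open} and positivity of intersections, every point of $S_b$ persists for
nearby fibres. So $S_b$ is non-empty and depends continuously on $b$ in the
Hausdorff metric.

The cardinality of $S_b$ is bounded near $\Gamma$. Indeed, let $b_k\to\Gamma$ with
$b_k\neq\Gamma$, and let $\phi_k$ be of norm one and vanish on $\pi^{-1}(b_k)$. We
may assume $\phi_k\to\phi$. Near $0$ the zero set of $\phi$ lies in $\Gamma$, so
$\phi|_\Delta$ has an isolated zero at $0$, of some order $d$. All zeros of
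$\phi_k|_\Delta$ have positive index, so eventually $\#S_{b_k}\leq d$.

Choose a neighbourhood $O$ of $\Gamma$ so small that the maximum $m$ of $\#S_b$ on
$O$ is attained in every neighbourhood of $\Gamma$. The set where $\#S_b=m$ is
open. On it, the points of $S_b$ are given locally by continuous functions
$\zeta_1(b),\dots,\zeta_m(b)$. By Lemma \ref{holonomy}, the functions
$\zeta_i\circ\pi$ are holomorphic on every $J$-disc in their domain. Extend
$\prod_{i\neq j}(\zeta_i-\zeta_j)$ by zero to a continuous function on $O$. Its
pull-back to $\Delta$ is holomorphic where it is non-zero, hence holomorphic by
Rad\'o's theorem. It is not identically zero near $0$. So, after shrinking $O$, we
have $\#S_b=m$ for all $b\in O\setminus\{\Gamma\}$.

Put $z=\zeta_1\cdots\zeta_m$ on $O\setminus\{\Gamma\}$, and $z(\Gamma)=0$. Then
$z$ is continuous and vanishes only at $\Gamma$, and $z\circ\pi$ is holomorphic on
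every $J$-disc. Using two transverse foliations by $J$-discs, we see that
$\bar\partial(z\circ\pi)=0$ in the sense of distributions. So $z\circ\pi$ is
smooth, by elliptic regularity.

Choose a coordinate $\tilde\zeta$ on $\Delta$ near $0$ with
$z\circ\pi=\tilde\zeta^{\,r}$. Each point of $S_b$ has
$|\tilde\zeta|=|z(b)|^{1/r}$. By the definition of $z$, $|z(b)|$ is thus comparable
to $|z(b)|^{m/r}$, which forces $r=m$. It follows that
$S_b=\{\tilde\zeta^{\,m}=z(b)\}$. So $z$ is a homeomorphism from a neighbourhood of
$\Gamma$ onto a disc. Two such charts pull back to holomorphic functions on any
$J$-disc, so they are holomorphically compatible. Finally, $d\pi\neq0$ at the
points of $S_b$ for $b\neq\Gamma$ near $\Gamma$. The last statement follows by
compactness.
\end{proof}

\subsection{Proof of Theorem \ref{fibration}}
It remains to examine the critical values. Let $E\subset B$ be the finite set of
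exceptions in Proposition \ref{base}, and let $C$ be a fibre outside $E$. We regard
$\pi$ as a function vanishing on $C$. Its winding number on a small circle linking
$C$ is constant along the smooth locus of $C$, so it equals $1$. Hence the order of
vanishing of $\pi$ on a $J$-disc equals the local intersection number of the disc
with $C$. In particular $d\pi\neq0$ at the smooth points of $C$. By the adjunction
formula there are two cases. Either $C$ is an embedded torus, and so a regular
fibre. Or $C$ is rational with a single singular point $x$, of multiplicity two; in
this case $\chi(C)\geq1$ and the Hessian of $\pi$ at $x$ is non-zero.

We claim that such a critical point $x$ is isolated. Take a frame $T_1,T_2$ of
$(1,0)$-fields and put $p_i=T_i\pi$. Since $\bar\partial\pi=0$, we have
$\bar\partial p_i=O(|p_1|+|p_2|)$. We may assume $dp_2\neq0$ at $x$. This
differential is complex linear, so $R=\{p_2=0\}$ is a smooth surface near $x$. Its
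tangent planes are at distance $O(|p_1|)$ from the complex lines
$\ker\partial p_2$. Give $R$ the complex structure obtained by orthogonal
projection onto these lines. Then $|\bar\partial p_1|\leq\mathrm{const}\,|p_1|$ on
$R$. If $p_1$ vanished on $R$ near $x$, the surface $R$ would consist of critical
points and would lie in $C$, which is impossible. So $x$ is an isolated zero of
$p_1|_R$, as claimed.

The critical values are therefore discrete in $B\setminus E$. Remove from $B$ small
discs around the points of $E$, bounded by regular values, and let $X$ be the
preimage of what remains. The Euler characteristic of $X$ is the sum of those of
its singular fibres, so their number is at most $\chi(X)\leq2+b_2(X)$. Each
component of $\partial X$ is a torus bundle over a circle and has $b_2\leq3$. The
Mayer--Vietoris sequence gives $b_2(X)\leq b_2(M)+3\,\#E$. This bound does not
depend on the discs, so there are finitely many critical values. $\Box$

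\section{Semi-flat elliptic fibrations}

In this section $\pi:M\to B$ is any elliptic fibration, with fibre class $F$. Let
$B^0$ be the set of regular values and $M^0=\pi^{-1}(B^0)$. Apply Lemma \ref{near}
to regular fibres approaching a given fibre $\Gamma$. We get
$F=\sum n_i[\Gamma_i]$, and Lemma \ref{zar} applies to $\Gamma$.

\subsection{The normal form}

\begin{prop}\label{normal}
If $h^-_J\geq2$, then $K^2\leq0$ and the fibration is semi-flat.
\end{prop}

\begin{proof}
By adjunction $K\cdot F=0$. An irreducible curve which is not contained in a fibre
meets $F$ positively. So, by Theorem \ref{BZ}, $K$ is a combination of components
of fibres, and $K^2\leq0$ by Lemma \ref{zar}.

A $J$-disc transverse to a regular fibre is a $J$-holomorphic section over a disc
with coordinate $z=x+iy$. Taking it as origin, uniformize the fibres. We obtain
coordinates $(z,s,t)$ in which $ds+\tau(z)dt$ is a holomorphic 1-form on each
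fibre. The $(1,0)$-forms on $M$ are then spanned by $dz$ and
\[ \eta=ds+\tau\,dt+c\,d\bar z, \]
where the function $c$ vanishes on the section $s=t=0$. We show that $c=0$.

Let $\phi=f\,dz\wedge\eta\in V$. The $dz\wedge ds\wedge dt$ component of
$d\re\phi=0$ says that $f$ is holomorphic on the fibres, so $f=f(z)$. Now
\[ \re\phi=\re\big(f\,dz\wedge(ds+\tau\,dt)\big)+2\im(fc)\,dx\wedge dy , \]
and the first term is invariant under translations in $s$ and $t$. Hence the
differential of $\im(fc)$ along a fibre is translation invariant. It is also exact,
so it is zero, and $\im(fc)=0$. By \eqref{E4}, the ratio of two independent elements
of $V$ cannot be real on an open set, since it would be locally constant there. So
on a dense set of fibres $f$ takes all complex values as $\phi$ ranges over $V$.
Thus $c=0$.
\end{proof}

\noindent Theorem \ref{main} (i) follows from Theorem \ref{fibration} and
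Proposition \ref{normal}.

\subsection{Proof of Theorem \ref{main} (ii)}
Assume that $\pi$ is semi-flat. Let $W$ be the orthogonal complement of $H^-_J$ in
$H^2(M;\R)$. The cup product is non-degenerate on $W$, with positive index
$b^+-h^-_J$. Anti-invariant forms restrict to zero on curves, so $W$ contains the
class of every curve. We prove the following substitute for the Hodge index theorem.

\begin{prop}\label{hodge}
If $\mathfrak a\in W$ and $\mathfrak a\cdot F=0$, then $\mathfrak a^2\leq0$.
\end{prop}

\begin{proof}
By Lemma \ref{zar}, there is a real combination $D$ of components of singular fibres
such that $\mathfrak a-D$ is orthogonal to all such components. Moreover
$(\mathfrak a-D)^2=\mathfrak a^2-D^2\geq\mathfrak a^2$. So we may assume that
$\mathfrak a$ restricts to zero on the singular fibres, and hence near them.
Represent it by a closed form $\psi$ with compact support in $M^0$. Since
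$\mathfrak a\cdot F=0$, $\psi$ is exact on each fibre. The fibrewise Green operator
gives a compactly supported 1-form whose differential agrees with $\psi$ on all
fibres. Subtracting it, we may assume that $\psi$ restricts to zero on the fibres.

Let $\mathcal H$ be the flat bundle over $B^0$ whose fibres are the groups
$H^1(\pi^{-1}(b);\R)$, and let $\mathcal E=T^*B^0\otimes\mathcal H$. In the
coordinates \eqref{model}, sections of $\mathcal E$ are forms
$\alpha\wedge ds+\beta\wedge dt$, with $\alpha,\beta$ 1-forms on the base. The
twisted exterior derivative is the ordinary $d$. Wedge product followed by
integration over the fibre gives a symmetric pairing
$\langle\cdot,\cdot\rangle$ on $\mathcal E$, with values in $\Lambda^2B^0$. The
complex structures of the base and the fibres give an orthogonal splitting
$\mathcal E=\mathcal E^+\oplus\mathcal E^-$, where
\[ \mathcal E^+=\{\re(f\,dz\wedge(ds+\tau dt))\},\qquad
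   \mathcal E^-=\{\re(f\,d\bar z\wedge(ds+\tau dt))\}. \]
The pairing is positive on $\mathcal E^+$ and negative on $\mathcal E^-$. So
$\|\rho\|^2=\int\langle\rho^+,\rho^+\rangle-\int\langle\rho^-,\rho^-\rangle$
defines a Hilbert norm. A section of $\mathcal E^+$ is the same thing as the real
part of a $(2,0)$-form on $M^0$ which is holomorphic along the fibres.

Contracting $\psi$ with lifts of tangent vectors of $B^0$ gives closed 1-forms on
the fibres. Their classes define a closed, compactly supported section $\rho$ of
$\mathcal E$, and integration over the fibres gives
$\mathfrak a^2=\int\langle\rho,\rho\rangle$. Let $\rho_0$ be the component of
$\rho$ orthogonal to the closure of $\{d\sigma\,|\,\sigma\in
C^\infty_c(\mathcal H)\}$. Thus $\rho_0=\lim(\rho-d\sigma_k)$ for some $\sigma_k$.
For each $\sigma\in C_c^\infty(\mathcal H)$ we have
\[ \int\langle\rho_0^++\rho_0^-,d\sigma\rangle=0,\qquad
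   \int\langle\rho_0^+-\rho_0^-,d\sigma\rangle=0 . \]
The first equation holds by Stokes' theorem, and the second by orthogonality. So
$\rho_0^+$ is weakly closed. It therefore defines a weakly closed anti-invariant
form $\alpha$ on $M^0$, with $\int\alpha\wedge\alpha=\|\rho_0^+\|^2<\infty$. As
$\alpha$ is self-dual for any compatible metric on $M$, it lies in $L^2(M)$.

The singular fibres have finite 2-dimensional Hausdorff measure, hence zero
2-capacity (\cite{EG}, Section 4.7). That is, there are cut-off functions
$0\leq\chi_k\leq1$ vanishing near them, with $\chi_k\to1$ almost everywhere and
$\|d\chi_k\|_{L^2}\to0$. It follows that $\alpha$ is weakly closed on all of $M$.
Being self-dual, it is harmonic and smooth. So $[\alpha]\in H^-_J$, and
\[ 0=\mathfrak a\cdot[\alpha]=\int\langle\rho,\rho_0^+\rangle
    =\int\langle\rho_0,\rho_0^+\rangle=\|\rho_0^+\|^2 . \]
Finally,
$\mathfrak a^2=\lim\int\langle\rho-d\sigma_k,\rho-d\sigma_k\rangle
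=-\|\rho_0^-\|^2\leq0$.
\end{proof}

If $F=0$, Proposition \ref{hodge} shows that $W$ has positive index $0$. If
$F\neq0$, it shows that the positive index is at most $1$. In that case $F$ is a
non-zero null vector of the non-degenerate space $W$, so the positive index is
exactly $1$. This proves Theorem \ref{main} (ii). $\Box$

\vspace{0.2cm}

Corollary \ref{gap} follows from parts (i) and (ii), from the formula for $h^-_J$ on
complex surfaces, and from Proposition \ref{normal}, since $K^2=2\chi+3\sigma$.

\section{Non-integrable examples}

\subsection{Elliptic examples}

\begin{prop}\label{bundles}
(i) For every $k\geq0$ there is a compact connected almost K\"ahler 4-manifold with
$J$ non-integrable and $h^-_J=k$.

(ii) For every $g\geq1$ there is such a manifold with $h^-_J=2g-2$ which admits no
complex structure.

(iii) On a compact complex elliptic surface there are non-integrable structures
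with $h^-_J=2p_g$, arbitrarily close to the complex structure.
\end{prop}

\begin{proof}
Let $B$ be a Riemann surface of genus $g$, and let $M\to B$ be the flat
$\R^2/\Z^2$-bundle given by a homomorphism $\varrho:\pi_1(B)\to SL_2(\Z)$. Choose
positively oriented, translation invariant complex structures on the fibres,
varying smoothly but not holomorphically. Together with the complex structure of
$B$ on the flat horizontal distribution, they define a non-integrable $J$ of the
form \eqref{model}. It is compatible with the symplectic form
$\omega_B+ds\wedge dt$, where $\omega_B$ is an area form on $B$. In particular
$F\neq0$.

We have $\chi=0$. Also $K$ is pulled back from $B$, so $\sigma=0$ and $b^+=b_1-1$.
The bundle has a section, so $b_1=2g+r$, where $r$ is the dimension of the invariant
part of $H^1(T^2;\R)$. By Theorem \ref{main} (ii),
\[ h^-_J=2g+r-2 . \]
Let $A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The trivial
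homomorphism gives $h^-_J=2g$. Sending one standard generator to $A$ and the others
to the identity gives $h^-_J=2g-1$. This proves (i).

Using $-A$ in place of $A$ gives $r=0$, so $b_1$ is even. A complex structure on $M$
would then be K\"ahler (\cite{BHPV}, Theorem IV.3.1). But $M$ has a double cover
with $r=1$, whose first Betti number is odd. This proves (ii).

A complex elliptic surface is semi-flat, with $\tau$ holomorphic. Add to $\tau$ a
small non-zero function with compact support in one chart. The result is
non-integrable and semi-flat, and $h^-_J$ is unchanged by Theorem \ref{main} (ii).
\end{proof}

\begin{remark}\label{explicit}
{\rm The simplest case can be checked by hand. On $B\times T^2$ take $\tau=ie^h$,
with $h$ a non-constant real function on $B$. For a 1-form $\alpha$ on $B$, the form
\[ \alpha\wedge ds-e^h(*\alpha)\wedge dt \]
is anti-invariant. It is closed exactly when $d\alpha=d(e^h*\alpha)=0$, and by Hodge
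theory these equations have $2g$ independent solutions. For $g\geq2$ this
contradicts Theorem 1 of \cite{LU}. Proposition 14 of that preprint would force the
Nijenhuis tensor to vanish wherever two closed anti-invariant forms are pointwise
independent, and this fails here.}
\end{remark}

\subsection{Three forms do not give local rigidity}

\begin{prop}\label{flex}
Let $(M,J)$ be a compact complex surface with $p_g\geq2$. There are non-integrable
structures $\tilde J$ with $h^-_{\tilde J}\geq3$ which are arbitrarily close to $J$
and agree with $J$ outside a small ball.
\end{prop}

\begin{proof}
Let $\phi_1,\phi_2$ be independent holomorphic 2-forms. On a small ball around a
general point there are holomorphic coordinates $(z,w)$ with $\phi_1=dz\wedge dw$
and $\phi_2=z\phi_1$. Put $\alpha_1=\re\phi_1$, $\alpha_2=\re(i\phi_1)$ and
$\alpha_3=\re\phi_2$. With $z=x+iy$, we have $\alpha_3=x\alpha_1+y\alpha_2$ on the
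ball. For a small function $h\not\equiv0$ with compact support in the ball, let
\[ \tilde\alpha_1=\alpha_1+d(h\,dx),\qquad
   \tilde\alpha_3=\alpha_3+d(hx\,dx). \]
Then $\tilde\alpha_3=x\tilde\alpha_1+y\alpha_2$ on the ball. The plane spanned by
$\tilde\alpha_1$ and $\alpha_2$ is positive for the wedge product. So it is
$\Lambda^-_{\tilde J}$ for a unique $\tilde J$ near $J$, and $\tilde J=J$ off the
support of $h$. The forms $\tilde\alpha_1,\alpha_2,\tilde\alpha_3$ are closed,
$\tilde J$-anti-invariant, and independent in cohomology.

If $\tilde J$ were integrable, $\alpha_2$ and $\tilde\alpha_1$ would be the real
parts of holomorphic 2-forms. Their ratio is $i$ off the support of $h$, hence
everywhere. Then $0=\tilde\alpha_1\wedge\alpha_2=dh\wedge dx\wedge\alpha_2$. This
makes $h$ constant along a family of parallel lines, so $h=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main} (iii)}
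The surface $S\subset\mathbb{CP}^4$, with coordinates $z_0,\dots,z_4$, is smooth.
Indeed, at a singular point $z_j^3=cz_j$ for all $j$ and some $c$. The non-zero
$z_j^2$ would all be equal, contradicting $\sum z_j^2=0$. By adjunction
$K=\mathcal O(1)$, so $K^2=8$, $p_g=5$ and $b^+=11$.

\subsubsection{The almost complex structures}
For small $\epsilon\geq0$, let $q$ be the symmetric 4-linear form on $\C^5$ with
\[ q(z,z,z,z)=\Big(\sum z_j^2\Big)^2+\epsilon\sum z_j^4 . \]
It has real coefficients. Put $p=|z|^{-2}\sum z_j^3\bar z_j$, and define
\[ S_\epsilon=\Big\{[z]\in\mathbb{CP}^4\;\Big|\;
   \sum z_j^2=-\epsilon p,\ \ \sum z_j^4=-\epsilon p^2\Big\}. \]
This is a connected real analytic submanifold, which converges smoothly to $S_0=S$
as $\epsilon\to0$. For $[z]\in S_\epsilon$ consider the covector
$\lambda_0(v)=\sum(z_j^3-pz_j)v_j$. The defining equations give
\begin{equation}\label{bitangent}
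q(z,z,z,\cdot)=\epsilon\lambda_0,\qquad \lambda_0(z)=\lambda_0(\bar z)=0 .
\end{equation}
Thus, for $\epsilon>0$, $S_\epsilon$ parametrizes real lines which are tangent to the
quartic $q=0$ at two conjugate points $[z]$ and $[\bar z]$. The covector $\lambda_0$
is non-zero and $h=q(z,z,\bar z,\bar z)$ is positive, because this is so at
$\epsilon=0$.

The tangent vectors to the cone over $S_\epsilon$ lie in $\ker\lambda_0$. This is
clear for $\epsilon=0$, and for $\epsilon>0$ it follows by differentiating
$q(z,z,z,z)=0$. So we have a real linear map
\[ T_{[z]}S_\epsilon\longrightarrow\ker\lambda_0/(\C z+\C\bar z)\cong\C^2 . \]
For $\epsilon=0$ it is a complex linear isomorphism, as $\bar z$ is not tangent to
the quadric. For small $\epsilon$ it is therefore an isomorphism, and we use it to
define an almost complex structure $J_\epsilon$ on $S_\epsilon$. Clearly
$J_\epsilon\to J_0$.

Define a 2-form $\Omega$ on the cone by
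\[ \det(z,\bar z,v_1,v_2,v)=h^{1/2}\,\Omega(v_1,v_2)\,\lambda_0(v)
   \quad\mbox{for all } v\in\C^5 . \]
This makes sense because the left side vanishes for $v\in\ker\lambda_0$. Under
$z\mapsto cz$ the form $\Omega$ is multiplied by $c^{-1}$. So the forms
$\phi_j=z_j\Omega$ descend to real analytic $(2,0)$-forms on
$(S_\epsilon,J_\epsilon)$. Their real parts are linearly independent for small
$\epsilon$, since $S$ lies in no hyperplane.

\subsubsection{The real parts are closed}
Let $\epsilon>0$, and choose a local lift $z$ with $h=1$. Put
$\lambda=q(z,z,z,\cdot)$ and $\mu=q(z,z,\bar z,\cdot)$, so that $\mu(z)=0$ and
$\mu(\bar z)=1$. We work on the open set where $\lambda$ and $\bar\lambda$ are
independent. It is non-empty: the point $z_j=e^{2\pi ij/5}$ has $p=0$ and lies on
$S_\epsilon$, and there $\lambda_0=(z_j^3)$ and $\bar\lambda_0=(z_j^2)$.

Define $y\in\C^5$ and $n\in\R^5$ locally, so that $\lambda,\mu,\bar\mu$ vanish on $y$
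and on $n$, and
\[ \bar\lambda(y)=1,\qquad\det(z,\bar z,y,\bar y,n)=1 . \]
Since $\lambda(dz)=0$, we can write
\[ dz=\omega\,z+\psi\,\bar z+e^1y+e^2n . \]
Here $e^1,e^2$ is a $(1,0)$-coframe for $J_\epsilon$. With $e=e^1\wedge e^2$, taking
$v=\bar y$ in the definition of $\Omega$ gives $\Omega=-\epsilon e$. Differentiating
$q(z,z,z,\bar z)=0$ and $h=1$ gives
\[ \psi=-\tfrac13\bar e^1,\qquad\omega+\bar\omega=0 . \]
Let $\kappa$ be the $y$-component of $dy$, and let $\nu$ be the $n$-component of $dn$.
The $y$- and $n$-components of $d^2z=0$ read
\begin{align*}
de^1&\equiv(\omega-\kappa)\wedge e^1 \pmod{e^2},\\
de^2&\equiv(\omega-\nu)\wedge e^2+\psi\wedge\bar e^2\pmod{e^1}.
\end{align*}
Hence
\[ de=(2\omega-\kappa-\nu)\wedge e+\tfrac13\,e^1\wedge\bar e . \]
The determinant of the frame is constant, so
$\omega+\bar\omega+\kappa+\bar\kappa+\nu=0$, that is, $\kappa+\nu=-\bar\kappa$. Since
$\lambda(\bar y)=1$ and $\mu(\bar y)=0$,
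\[ \bar\kappa=\lambda(d\bar y)=-3\,q(z,z,dz,\bar y)\equiv-3\omega
   \pmod{e^1,e^2}. \]
Therefore
\begin{equation}\label{de}
de=-\omega\wedge e+\tfrac13\,e^1\wedge\bar e ,
\end{equation}
and so
\[ d(z\,e)=(\omega z+\psi\bar z)\wedge e+z\,de
   =\tfrac13\big(z\,e^1\wedge\bar e-\bar z\,\bar e^1\wedge e\big). \]
This vector valued form is purely imaginary. Thus $d\re\phi_j=0$ on a non-empty open
set, and by analyticity on all of $S_\epsilon$.

We conclude that $h^-_{J_\epsilon}\geq5$. By \eqref{de}, $de$ has a non-zero
$(1,2)$-part, so $J_\epsilon$ is not integrable. Since $K^2=8>0$, Proposition
\ref{normal} shows that $J_\epsilon$ has no elliptic fibration. Theorem
\ref{fibration} then gives $h^-_{J_\epsilon}=5$. $\Box$

\end{document}
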